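# A short proof that a smooth surface of degree $d$ contains at most $9d(d-2)$ lines

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $X\subset\mathbb P^3$ be a smooth surface of degree $d\ge3$ over a field of characteristic $0$ or $p>d$, and let $\ell$ be the number of lines on $X$.

**Known results.** Over $\mathbb C$, Salmon and Clebsch [C] obtained $\ell\le d(11d-24)$, and Segre [S] stated $\ell\le(d-2)(11d-6)$. Bauer and Rams [BR] proved, under the hypotheses above, that
$$\ell\le 11d^2-30d+18.$$
Better bounds are known for quartics ($64$, by Segre and Rams–Schütt [RS1]) and quintics ($127$, by Rams–Schütt [RS2]). For $d\ge6$, the Bauer–Rams bound is the best I know, and theirs is the only proof of it I know. I have not been able to search the recent literature.

**What is new.** We give a shorter, self-contained proof, which also lowers the leading coefficient from $11$ to $9$.

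> **Theorem.** For every smooth surface of degree $d\ge 3$ in $\mathbb P^3$, in characteristic $0$ or $p>d$,
> $$\ell\ \le\ 9d(d-2)-\frac{4d(d-3)}{3d-4}.$$

Since $11d^2-30d+18=9d(d-2)+2(d-3)^2$, this contains the Bauer–Rams theorem and improves it for every $d\ge4$.

**The idea.** At a general point of $X$ there are two asymptotic lines, that is, lines with contact of order at least three. Consider the curve along which one of them meets a fixed general line of $\mathbb P^3$. Where this curve crosses a line $L\subset X$, the *other* asymptotic line is $L$, so it has contact of order at least four. This last condition is the vanishing of a section of a line bundle on the curve, and the degree of that bundle gives the bound.

Thus the proof consists of one local estimate and one intersection number. It does not need the following ingredients of [BR]:

- the class and multiplicities of the flecnodal divisor;
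- the distinction between lines of the first and second kind;
- Segre's bound $8d-14$ for the lines meeting a line of the first kind;
- the case analysis of coplanar lines.

The two preliminary facts for which [BR] invokes Zak, McCrory–Shifrin and Voloch are proved directly in §2. We quote only textbook facts on adjunction, Fano schemes and Chern classes [EH].

**Credit.** Studying lines through fourfold contact goes back to Salmon. Segre tested the second asymptotic direction along a line of $X$, and we carry out that test along a different curve. Lemma 2 is the Monge–Salmon–Cayley theorem, due to Voloch [V] in positive characteristic. Its proof below follows the classical differentiation argument.

## 2. Preliminaries

We may assume that the ground field $k$ is algebraically closed. Let $f$ be an equation of $X$, let $T$ be its tangent bundle, and let $H$ be the hyperplane class. By adjunction, $\det T=\mathcal O(4-d)$, and a line $L\subset X$ has normal bundle $\mathcal O_L(2-d)$. The tangent space $H^0(N_{L/X})$ to the Fano scheme of lines is therefore zero, so $\ell$ is finite. Let $\Lambda$ be the sum of all lines on $X$, a divisor of degree $\ell$.

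For $u\in T_P$, expand in an affine chart:
$$f(P+\tau u)=q(u)\,\tau^2+c(u)\,\tau^3+\cdots .$$
A change of chart multiplies $f$ by a unit and reparametrizes the line by $\tau\mapsto\tau+O(\tau^2)$. Hence $q$ is a global quadratic form on $T$ with values in $\mathcal O(d)$. Likewise, *when $q(u)=0$*, the value $c(u)$ is a well-defined element of the fibre of $\mathcal O(d)$.

Call $P$ *flat* if $q$ vanishes on $T_P$. Call $P$ a *flecnode* if $q(u)=c(u)=0$ for some nonzero $u\in T_P$. The flecnodes form a closed set $\Sigma$, defined locally by the resultant of $q$ and $c$. It contains all flat points and all lines of $X$.

**Adapted coordinates.** Given a point of $X$, take affine coordinates $x,y,z$ centred there, with tangent plane $z=0$. Formally, $f$ is a unit times $g(x,y)-z$, where $g\in k[[x,y]]$ is the expansion of the function $z|_X$. On the tangent vector $s\partial_x+t\partial_y$ we then have
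$$q=\tfrac12(s\partial_x+t\partial_y)^2g,\qquad c=\tfrac16(s\partial_x+t\partial_y)^3g, \tag{1}$$
up to multiplying both forms by a unit and adding a multiple of $q$ to $c$. We only evaluate $c$ on zeros of $q$, so we may use (1) in local computations.

**Lemma 1.** *There are only finitely many flat points.*

*Proof.* Otherwise there is an integral projective curve $E$ of flat points. Use homogeneous coordinates, and write $f_i,f_{ij}$ for the partial derivatives of $f$. At each point of $E$, the form $\sum f_{ij}u_iu_j$ vanishes on the hyperplane $\sum f_iu_i=0$. The $f_i$ have no common zero on $X$, so division gives
$$\sum f_{ij}u_iu_j=\Big(\sum f_iu_i\Big)\Big(\sum h_iu_i\Big)\quad\text{along }E,$$
with unique regular coefficients $h_i$, homogeneous of degree $(d-2)-(d-1)=-1$. Thus $h_i\in H^0(E,\mathcal O_E(-1))=0$, and all $f_{ij}$ vanish on $E$. Euler's formula gives $(d-1)f_i=0$ on $E$ for all $i$, contradicting smoothness. ∎

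**Lemma 2.** $\Sigma\ne X$.

*Proof.* Suppose $\Sigma=X$. Take adapted coordinates, and regard $g$ and its derivatives as elements of $k(X)$. The forms (1) have a common zero over an extension of $k(X)$. After possibly exchanging $x$ and $y$, write it as $(1,m)$. Since $q\neq0$ by Lemma 1, the extension $k(X)(m)$ has degree at most two. It is therefore separable, and $\partial_x,\partial_y$ extend to it.

Put $\delta=\partial_x+m\partial_y$. We claim that $\delta m=0$. Applying $\delta$ to
$$g_{xx}+2mg_{xy}+m^2g_{yy}=0 \tag{2}$$
and using $c(1,m)=0$ gives $(g_{xy}+mg_{yy})\,\delta m=0$. If the first factor vanishes, then by (2)
$$g_{xy}+mg_{yy}=0\quad\text{and}\quad g_{xx}+mg_{xy}=0,$$
and $g_{yy}\ne0$ because $q\neq0$. Subtracting $\partial_y$ of the second equation from $\partial_x$ of the first gives $0=m_xg_{yy}-m_yg_{xy}=g_{yy}\,\delta m$. This proves the claim.

Let $P=(x,y,g)$ be the generic point of $X$, and put $u=\delta P=(1,m,g_x+mg_y)$. The claim and (2) give $\delta u=0$. Hence, for all $j$,
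$$\frac{d^j}{d\tau^j}f(P+\tau u)\Big|_{\tau=0}=\delta^j\big(f(P)\big)=0 .$$
As $d!\ne0$ in $k$, the polynomial $f(P+\tau u)$ is zero. So a line of $X$ passes through the generic point, contradicting the finiteness of $\ell$. ∎

## 3. The second asymptotic direction

**Proposition.** *Let $\nu:C\to X$ be a morphism from a smooth connected projective curve, with $\nu(C)\not\subset\Sigma$. Let $A\subset\nu^*T$ be a line subbundle on which $q$ vanishes. Suppose that no fibre $A_o$ is the direction of a line of $X$ through $\nu(o)$. Then*
$$\deg\nu^*\Lambda\ \le\ (10d-24)\deg\nu^*H+3\deg A .$$

*Proof.* **The section.** Consider the quotient map
$$\beta:\nu^*T\to\nu^*T/A\cong A^{-1}(4-d).$$
Since $q$ vanishes on $A$, it factors as $q=\beta\lambda$ for a linear form $\lambda:\nu^*T\to A(2d-4)$. Since $T$ has rank two and determinant $\mathcal O(4-d)$, we can write
$$\lambda(u)=w\wedge u,\qquad w\in H^0\big(C,\ \nu^*T\otimes A(3d-8)\big).$$
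Then $\lambda(w)=0$, so $q(w)=0$, and we obtain a well-defined section
$$c(w)\in H^0\big(C,\ A^{3}(10d-24)\big).$$
Over a point outside $\Sigma$ we have $q\ne0$, hence $w\ne0$, hence $c(w)\neq0$. So the section is nonzero, and it suffices to prove that for every $o\in C$,
$$\operatorname{ord}_o c(w)\ \ge\ \operatorname{ord}_o\nu^*\Lambda. \tag{3}$$

**The right side of (3).** Let $n$ be the number of lines of $X$ through $P=\nu(o)$. We may assume $n\ge1$. Take adapted coordinates at $P$, let $r\ge2$ be the order of the power series $g$, and put $\mu=\min(\operatorname{ord}_ox,\operatorname{ord}_oy)$.

The $n$ lines lie in the plane $z=0$. Their local equations on $X$ are pairwise independent linear forms in $x,y$, each dividing $g$. In particular $n\le r$. Any two of these forms span $\langle x,y\rangle$, so at most one has order greater than $\mu$ at $o$. Choose the coordinates so that $y$ is one of these forms, of largest order. Then
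$$\operatorname{ord}_o\nu^*\Lambda=\operatorname{ord}_oy+(n-1)\mu. \tag{4}$$

**The left side of (3).** Write the forms (1) as
$$q=q_0s^2+q_1st+q_2t^2,\qquad c=c_0s^3+c_1s^2t+c_2st^2+c_3t^3.$$
The fibre $A_o$ is not the direction $(1,0)$ of the line $y=0$. So near $o$, the bundle $A$ is spanned by $(a,1)$ with $a$ regular, and
$$q=(s-at)(q_0s+bt),\qquad b=q_1+aq_0.$$
Up to units, therefore, $w=(b,-q_0)$ and
$$c(w)=c_0b^3-q_0\,(c_1b^2-c_2bq_0+c_3q_0^2).$$
Since $y$ divides $g$, it divides $q_0=g_{xx}/2$ and $c_0=g_{xxx}/6$. The second derivatives of $g$ lie in $(x,y)^{r-2}$, so $q_0$ and $b$ have order at least $(r-2)\mu$ at $o$. Hence
$$\operatorname{ord}_oc(w)\ \ge\ \operatorname{ord}_oy+2(r-2)\mu. \tag{5}$$

**Comparison.** By (4) and (5), it remains to check that $2(r-2)\ge n-1$. If $r\ge3$, then $2(r-2)\ge r-1\ge n-1$. If $r=2$, then $q$ vanishes on at most two directions at $P$. One of them is $A_o$, which is not the direction of a line of $X$, so $n=1$. ∎

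## 4. Proof of the Theorem

Let $\pi:W\to X$ be the $\mathbb P^1$-bundle of tangent directions. A point of $W$ is a point of $X$ together with a line of $\mathbb P^3$ tangent to $X$ there. Let $\mathcal A\subset\pi^*T$ be the tautological line subbundle, put $\xi=c_1(\mathcal A^{-1})$, and write $H$ also for $\pi^*H$. We use two effective divisors on $W$.

- The zero divisor $Y$ of $q|_{\mathcal A}$ has class $2\xi+dH$.
- For a line $M\subset\mathbb P^3$, the tangent lines meeting $M$ form a divisor $D_M$, the pullback of a Plücker hyperplane section. Its class is $\xi+2H$, because the tautological rank two bundle of the Grassmannian pulls back to an extension of $\mathcal A(-1)$ by $\mathcal O(-1)$.

By Lemmas 1 and 2, the set $B=Y\cap\pi^{-1}(\Sigma)$ has dimension at most one. Pick a point on each irreducible component of $Y$ and of $B$. Choose $M$ disjoint from the finitely many corresponding tangent lines and from all lines of $X$. Then $D_M$ contains no component of $Y$ or of $B$. So
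$$\Gamma=Y\cdot D_M$$
is an effective $1$-cycle meeting $B$ in a finite set, and no component of $\Gamma$ maps into $\Sigma$. Every tangent line parametrized by $\Gamma$ meets $M$, so none lies on $X$.

The Proposition therefore applies to the normalization of each component of $\Gamma$, with $A$ the pullback of $\mathcal A$. Summing with multiplicities gives
$$\Gamma\cdot\pi^*\Lambda\ \le\ (10d-24)\,\Gamma\cdot H-3\,\Gamma\cdot\xi. \tag{6}$$

It remains to evaluate these numbers. The total Chern class of $T$ is $(1+H)^4/(1+dH)$, so $c_1(T)=(4-d)H$ and $c_2(T)=(d^2-4d+6)H^2$. The projective bundle relation $\xi^2+c_1(T)\xi+c_2(T)=0$ gives
$$\pi_*\xi=[X],\qquad \pi_*\xi^2=(d-4)H,\qquad \xi^3=c_1(T)^2-c_2(T)=d(10-4d).$$
Since $\Gamma$ has class $2\xi^2+(d+4)\xi H+2dH^2$, we get
$$\pi_*\Gamma=(3d-4)H,\qquad \Gamma\cdot\xi=d(d^2-6d+4).$$
Thus (6) reads
$$
\begin{aligned}
(3d-4)\,\ell&\le d(10d-24)(3d-4)-3d(d^2-6d+4)\\
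&=9d(d-2)(3d-4)-4d(d-3).
\end{aligned}
$$
Dividing by $3d-4$, we conclude that
$$\ell\ \le\ 9d(d-2)-\frac{4d(d-3)}{3d-4}\ \le\ 11d^2-30d+18. \qquad ∎$$
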